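\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{eg}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\smnoind}{\smallskip\noindent}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\KH}{\mathfrak{H}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

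\title{Dual spaces of reduced $C^*$-algebras of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The purpose of this article is to determine the dual operator system of the reduced $C^*$-algebra of a hyperbolic group.

We show that if a countable group $G$ is weakly amenable and biexact (every hyperbolic group is), then any tempered representation of $G$ that is disjoint from the regular representation generates an injective von Neumann algebra.
When $G$ is not amenable, this gives
$$C_r^*(G)^{**}\cong L(G)\oplus \mathcal{O}_2^{**}.$$
In particular, for $n\geq 2$, the non-nuclear $C^*$-algebra $C^*_r(\mathbb{F}_n)$ has exactly one non-injective factor representation, up to quasi-equivalence.
A corresponding result holds for reduced crossed products of separable unital nuclear $C^*$-algebras by such groups.

It follows that, for two non-amenable groups of this kind, the dual operator systems of their reduced $C^*$-algebras are isomorphic if and only if their von Neumann algebras are isomorphic.

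Moreover, the dual space $C^*_r(G)^*$ has the completely bounded approximation property.
For free groups the constant is one.
Thus, there is a non-nuclear $C^*$-algebra whose dual space has the metric approximation property.
\end{abstract}

\maketitle

\section{Introduction}

Choi and Effros showed in \cite{CE} that the dual of a finite dimensional unital operator system is again an operator system.
Ng extended this to infinite dimensions in \cite{Ng}.
In particular, he attached to each $C^*$-algebra $A$ an operator system $A^\rd$, which is the matrix ordered space $A^*$ with a canonical equivalent matrix norm.
One of his stated goals was a duality theory for tensor products.
For recent work on the general framework, see \cite{DN, NT}.

\medskip

To use such a duality, one has to know what $A^\rd$ looks like.
For nuclear $C^*$-algebras there is a good answer.
By the theorems of Connes and of Choi and Effros (\cite{Con76, CE-inj, CE-app}), $A$ is nuclear if and only if $A^{**}$ is injective, if and only if the identity of $A^*$ can be approximated by completely positive finite rank contractions.
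For a non-nuclear algebra, describing $A^\rd$ requires control of \emph{all} representations of $A$, and there is no hope of listing them.
Moreover, Glimm's theorem suggests that bad behaviour propagates: as soon as a separable $C^*$-algebra has one representation that is not of type I, its representations generate every properly infinite injective von Neumann algebra with separable predual (\cite{Mar}; see also Lemma \ref{lem:inj-part}).
One might expect a single non-injective representation to produce many others in the same way.

\medskip

In this article, we show that this does not happen for the basic example of a simple non-nuclear $C^*$-algebra.
Let $G$ be a countable group that is weakly amenable and biexact (see Definition \ref{defn:groups}); for instance, a free group or any hyperbolic group.
Our main result is the following (see Theorem \ref{thm:main} and Theorem \ref{thm:dual}(a)).

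\begin{quote}
\emph{Every representation of $C^*_r(G)$ that is disjoint from the regular representation generates an injective von Neumann algebra. If $G$ is not amenable, then}
$$C^*_r(G)^{**}\cong L(G)\oplus \CO_2^{**}.$$
\end{quote}

\noindent
Here $L(G)$ is the group von Neumann algebra and $\CO_2$ is the Cuntz algebra.
So the regular representation is the only source of non-nuclearity of $C^*_r(G)$.
We prove the first statement more generally for reduced crossed products $B\rtimes_r G$ with $B$ nuclear.
Neither of the two assumptions on $G$ can be dropped (Example \ref{eg:sharp}).

\medskip

This has three consequences for duality.
The first is that $C^*_r(G)^\rd$ remembers $L(G)$ and nothing else: for non-amenable $G$ and $H$ as above, $C^*_r(G)^\rd$ and $C^*_r(H)^\rd$ are isomorphic operator systems precisely when $L(G)\cong L(H)$ (Theorem \ref{thm:dual}(b)).

\medskip

The second concerns approximation properties.
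Haagerup proved in \cite{Haa} that $C^*_r(\BF_n)$ has the metric approximation property, and De Canni\`ere and Haagerup proved in \cite{DCH} that it has the completely contractive one.
Their approximating maps say nothing directly about the dual space, since the adjoints of these maps take values in the proper closed subspace $L(\BF_n)_*$.
We show that $C^*_r(\BF_n)^*$ nevertheless has the completely contractive approximation property (Corollary \ref{cor:ap}).
Hence, complete positivity cannot be omitted from the dual characterization of nuclearity quoted above.
We know of no earlier example of a non-nuclear $C^*$-algebra whose dual space has the approximation property.

\medskip

The third is a description of the dual cone of $C^*_r(G)\otimes_{\max} S$, for an arbitrary unital operator system $S$.
It is the sum of the dual cone of the minimal tensor product and the cone of completely positive maps from $S$ to $L(G)_*$ (Corollary \ref{cor:tensor}).

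\medskip

Let us describe the proof and its sources.
Suppose that a representation of $C^*_r(G)$ generates a von Neumann algebra $N$.
We first use weak amenability to show that $L^2(N)$, as a bimodule over $C^*_r(G)$, is weakly contained in $\ell_2(G)$ (Proposition \ref{prop:bimod}(a)).
This step rests on the self-polar forms of Connes and Woronowicz (\cite{Con74, Wor, PW}), and on the method by which Haagerup and Pisier pass from complete boundedness to complete positivity (\cite{Pis95} and \cite[Chapters 22 and 23]{Pis20}).
Bannon, Marrakchi and Ozawa used the same method for weak containment of bimodules in \cite{BMO}.
If the representation is disjoint from the regular one, then the approximating vectors in $\ell_2(G)$ must escape to infinity.
There the Akemann--Ostrand phenomenon \cite{AO} applies, and we conclude as in Ozawa's proof of solidity \cite{Oz-solid}.
The combination of weak amenability with biexactness is modelled on the work of Ozawa and Popa \cite{OP} and of Popa and Vaes \cite{PV}.
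Those papers study subalgebras of a fixed finite von Neumann algebra, whereas our theorem is about arbitrary representations of the $C^*$-algebra.

\medskip

The appendix contains two remarks.
The first is that rapid decay can replace weak amenability, which gives a more elementary proof for hyperbolic groups.
The second is a version of the main theorem in which no group appears.

\section{Preliminaries: dual operator systems and self-polar forms}

All $C^*$-algebras and $^*$-representations in this article are unital, except for the ideals $c_0(G)$ and the compact operators.
The algebraic tensor product is denoted by $\odot$, and $\bar A$ is the complex conjugate of a $C^*$-algebra $A$.
A representation or a state of $A\odot C$ is \emph{min-continuous} if it extends to $A\otimes_{\min} C$.
Inner products are linear in the first variable.

\medskip

Following \cite{Ng}, we identify $M_m(A^*)^+$ with the cone of completely positive maps from $A$ to $M_m(\BC)$.
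The operator system $A^\rd$ is $A^*$ with these cones and with the matrix norm
\begin{equation}\label{eqt:d-norm}
\|f\|^\rd := \sup\big\{\big\|[f_{i,j}(x_{k,l})]\big\| : x\in M_n(A)^+;\ \|x\|\leq 1;\ n\in \BN\big\}\qquad (f\in M_m(A^*)).
\end{equation}
It is shown in \cite{Ng} that $\|f\|^\rd\leq \|f\|\leq 4\|f\|^\rd$, where $\|\cdot\|$ is the usual dual matrix norm.
By Kaplansky's density theorem, one may let $x$ run through $M_n(A^{**})^+$ in \eqref{eqt:d-norm}.
Thus, a $^*$-isomorphism of biduals induces a completely isometric complete order isomorphism of dual operator systems.

\medskip

We collect here the standard results that will be used.
Part (a) is due to Connes, Effros--Lance and Choi--Effros, part (b) to Kirchberg, and part (c) to Anantharaman-Delaroche.
They can be found in \cite{BO} (Sections 3.8 and 9.3 for (a), Chapter 9 for (b), and Section 4.3 for (c)).

\begin{thm}\label{thm:known}
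(a) An injective von Neumann algebra $N$ is semidiscrete; that is, $\id_N$ is a point-weak-$^*$ limit of maps $\delta_i\circ\gamma_i$, where $\gamma_i:N\to M_{n_i}(\BC)$ and $\delta_i:M_{n_i}(\BC)\to N$ are normal unital completely positive maps.
In this case, the product map on $N\odot N'$ is min-continuous.

\smnoind
(b) Let $A$ be an exact $C^*$-algebra, and let $\pi$ and $\sigma$ be commuting representations of $A$ and of a $C^*$-algebra $C$.
If the product map on $A\odot C$ is min-continuous, then so is the product map on $\pi(A)''\odot C$.

\smnoind
(c) Let $\Gamma$ be a discrete group acting amenably on a compact space $X$.
For any action of $\Gamma$ on a $C^*$-algebra $D$, the full and the reduced crossed products of $C(X)\otimes_{\min} D$ by the diagonal action coincide.
\end{thm}

Let $N$ be a $\sigma$-finite von Neumann algebra in standard form on $L^2(N)$, with conjugation $J$.
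A faithful normal positive functional $\omega$ on $N$ is given by a cyclic and separating vector $\xi_\omega$ in the natural cone.
If $\Delta_\omega$ is the modular operator, then the \emph{self-polar form} of $\omega$ is
$$s_\omega(x,y) := \la xJyJ\xi_\omega,\xi_\omega\ra = \la \Delta_\omega^{1/2}x\xi_\omega, y\xi_\omega\ra \qquad (x,y\in N).$$
It is a positive Hermitian form, it is separately weak-$^*$-continuous, and $s_\omega(x,1) = \omega(x)$.

\medskip

If $\pi:A\to N$ is a $^*$-homomorphism with weak-$^*$-dense range, we define a representation $\pi^\st$ of $A\odot \bar A$ on $L^2(N)$ by
$$\pi^\st(a\otimes \bar b) := \pi(a)J\pi(b)J \qquad (a,b\in A).$$
We also put
$$\CP_A := \Big\{{\sum}_{j=1}^n a_j\otimes \bar a_j : n\in \BN;\ a_1,\dots,a_n\in A\Big\}.$$
This is a convex cone which contains $1$ and is closed under products and adjoints.

\medskip

The next lemma records the monotonicity and the maximality of self-polar forms (see \cite{PW, Wor}).
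We include short proofs of the versions that we need.

\begin{lem}\label{lem:self-polar}
Let $\omega$ be a faithful normal state on a von Neumann algebra $N$.

\smnoind
(a) Let $f$ be a faithful normal positive functional on a von Neumann algebra $M$.
Suppose that a linear map $T:M\to N$ satisfies
$$\omega\big(T(y)^*T(y)\big)\leq f(y^*y)\quad\text{and}\quad \omega\big(T(y)T(y)^*\big)\leq f(yy^*)\qquad (y\in M).$$
Then $s_\omega(T(y),T(y))\leq s_f(y,y)$ for all $y\in M$.

\smnoind
(b) Let $\pi:A\to N$ be a $^*$-homomorphism with weak-$^*$-dense range.
Suppose that $\Psi$ is a state on $A\otimes_{\max}\bar A$ with
$$\Psi(a\otimes \bar b) = \overline{\Psi(b\otimes \bar a)}\quad\text{and}\quad \Psi(a\otimes 1) = \omega(\pi(a))\qquad (a,b\in A).$$
Then $\Psi(a\otimes \bar a)\leq s_\omega(\pi(a),\pi(a))$ for all $a\in A$.
\end{lem}
\begin{proof}
(a) For $r>0$ and $x\in N$, set
$$K^\omega_r(x) := \inf\big\{\omega(u^*u) + r\,\omega(vv^*) : u,v\in N;\ x = u+v\big\}.$$
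One has $\omega(vv^*) = \|\Delta_\omega^{1/2}v\xi_\omega\|^2$, and $N\xi_\omega$ is a core for $\Delta_\omega^{1/2}$.
Hence, $K_r^\omega(x)$ is the infimum of $\|x\xi_\omega - \eta\|^2 + r\|\Delta_\omega^{1/2}\eta\|^2$ over all $\eta$ in the domain of $\Delta_\omega^{1/2}$.
By the spectral theorem,
$$K_r^\omega(x) = \big\la r\Delta_\omega(1+r\Delta_\omega)^{-1}x\xi_\omega, x\xi_\omega\big\ra.$$
Since $\int_0^\infty r\mu(1+r\mu)^{-1}r^{-3/2}\,dr = c\,\mu^{1/2}$ for $\mu\geq 0$, with a constant $c>0$, we get
$$c\, s_\omega(x,x) = \int_0^\infty K_r^\omega(x)\,r^{-3/2}\,dr.$$
The same formula holds for $f$, and the assumption gives $K^\omega_r(T(y))\leq K_r^f(y)$ for every $r>0$.

\smnoind
(b) Take $b\in A$ with $0\leq b\leq 1$.
The functional $a\mapsto \Psi(a\otimes \bar b)$ is positive and is dominated by $\omega\circ\pi$.
By the Radon--Nikodym theorem in the commutant $JNJ$, there is a unique $R_0(b)\in N$, with $0\leq R_0(b)\leq 1$, such that
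$$\Psi(a\otimes \bar b) = s_\omega(\pi(a),R_0(b))\qquad (a\in A).$$
This defines a unital positive linear map $R_0:A\to N$.
Taking $a=1$ and using the symmetry of $\Psi$, we see that $\omega\circ R_0 = \omega\circ \pi$.
As $\omega$ is faithful, the normal extension of $R_0$ to $A^{**}$ vanishes on the kernel of the normal extension of $\pi$.
Thus, $R_0 = R\circ \pi$ for a normal unital positive map $R:N\to N$.

The symmetry of $\Psi$ gives $s_\omega(x,Ry) = s_\omega(Rx,y)$ for $x,y\in \pi(A)$, and hence for all $x,y\in N$.
Repeated use of the Cauchy--Schwarz inequality now yields
$$|s_\omega(x,Rx)|\leq s_\omega(x,x)^{1-2^{-k}}\,\big|s_\omega(x,R^{2^k}x)\big|^{2^{-k}}\qquad (k\in \BN).$$
Since $\|R\|=1$, the last factor is at most $(\|x\|^2)^{2^{-k}}$.
It remains to put $x = \pi(a)$ and let $k\to \infty$.
\end{proof}

The following is a form of Haagerup's argument (see \cite[Chapter 23]{Pis20} and \cite{BMO}).

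\begin{lem}\label{lem:haagerup}
Let $\rho:A\to M$ and $\pi:A\to N$ be $^*$-homomorphisms with weak-$^*$-dense ranges into $\sigma$-finite von Neumann algebras.
Let $\omega$ be a faithful normal state on $N$, and set $\Phi(t) := \la \pi^\st(t)\xi_\omega,\xi_\omega\ra$.
If there is a constant $c$ with
$$\Phi(t)\leq c\,\|\rho^\st(t)\|\qquad (t\in \CP_A),$$
then $\|\pi^\st(t)\|\leq \|\rho^\st(t)\|$ for every $t\in A\odot \bar A$.
\end{lem}
\begin{proof}
Note that $\Phi\geq 0$ on $\CP_A$.
For $t\in \CP_A$ and $n\in \BN$, one has $(t^*t)^n\in \CP_A$, and so
$$\Phi(t)^2\leq \Phi(t^*t)\leq \Phi\big((t^*t)^n\big)^{1/n}\leq c^{1/n}\|\rho^\st(t)\|^2.$$
Hence, we may take $c=1$.

Let $\Omega$ be the state space of the $C^*$-algebra generated by the range of $\rho^\st$.
We regard its elements as functionals on $A\odot \bar A$, and put
$$\Omega_t := \{\Theta\in \Omega : \mathrm{Re}\,\Theta(t)\geq \Phi(t)\}\qquad (t\in \CP_A).$$
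Consider $t\in \CP_A$ and $h := (t+t^*)/2\in \CP_A$.
If $r\geq \|\rho^\st(h)\|$, then
$$r+\Phi(t) = \Phi(r1+h)\leq \|r1+\rho^\st(h)\| = r + {\max}_{\Theta\in \Omega}\,\Theta(h).$$
This shows that $\Omega_t\neq \emptyset$.
If $\Omega_{t_1}\cap\dots\cap \Omega_{t_n}$ were empty, then the compact convex set
$$\big\{\big(\mathrm{Re}\,\Theta(t_j) - \Phi(t_j)\big)_{j=1}^n : \Theta\in \Omega\big\}\subseteq \BR^n$$
could be strictly separated from the positive orthant.
This would give $r_1,\dots,r_n\geq 0$ with $\Omega_{r_1t_1+\dots+r_nt_n} = \emptyset$, which is impossible.
By compactness, some $\Theta$ lies in all the sets $\Omega_t$.

Since $J\rho^\st(a\otimes \bar b)J = \rho^\st(b\otimes \bar a)$, the formula $\Theta'(a\otimes \bar b) := \overline{\Theta(b\otimes \bar a)}$ also defines an element of $\Omega$.
Let $\Psi := (\Theta+\Theta')/2$.
The form
$$D(a,b) := \Psi(a\otimes \bar b) - \Phi(a\otimes \bar b)\qquad (a,b\in A)$$
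is Hermitian and positive semi-definite, and $D(1,1) = 0$.
Therefore $D(a,1) = 0$, which means that $\Psi(a\otimes 1) = \omega(\pi(a))$.
Lemma \ref{lem:self-polar}(b) now gives $D(a,a)\leq 0$ for all $a$.
Thus, $D = 0$ and $\Phi = \Psi\in \Omega$.
The conclusion follows because $\xi_\omega$ is cyclic for $\pi^\st$.
\end{proof}

For a $C^*$-algebra $A$, let $A^{**}_\infty$ be the largest central summand of $A^{**}$ that is both injective and properly infinite.
The last lemma of this section is a consequence of Glimm's theorem.
Results of this type go back to \cite{Mar, Ell}, and we give a proof for completeness.

\begin{lem}\label{lem:inj-part}
If $A$ is a separable $C^*$-algebra that is not of type I, then $A^{**}_\infty\cong \CO_2^{**}$.
\end{lem}
\begin{proof}
Let $\mathcal{J}$ be a set of representatives of the isomorphism classes of non-zero properly infinite injective von Neumann algebras with separable preduals.
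Its cardinality is at most that of $\BR$.
Put $\mathcal{R} := \prod_{(P,r)\in \mathcal{J}\times \BR}P$.
We will show that $A^{**}_\infty\cong \mathcal{R}$.
This suffices, since $\CO_2$ is nuclear, traceless and not of type I, so that $\CO_2^{**} = (\CO_2)^{**}_\infty\cong \mathcal{R}$.

The algebra $A^{**}_\infty$ is a product of at most continuum many algebras $\pi(A)''$, with $\pi$ cyclic.
Each of them has a separable predual.
Thus, $A^{**}_\infty$ is isomorphic to a central summand of $\mathcal{R}$.

Conversely, by Glimm's theorem in the form of \cite[Theorem 6.7.3]{Ped}, there is a closed projection $q\in A^{**}$ such that $qAq$ is a $C^*$-algebra isomorphic to the CAR algebra $F$.
If $g$ is a state on $qAq$, then the state $a\mapsto g(qaq)$ on $A$ vanishes on the open projection $1-q$.
So every state on $qAq$ extends to a normal state on $qA^{**}q$, and therefore $qA^{**}q\cong F^{**}$.

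By \cite{Con76} and \cite{EW}, each $P\in \mathcal{J}$ is generated by a representation $\pi_P$ of $F$.
Choose pairwise inequivalent irreducible representations $\sigma_{P,r}$ of $F$, indexed by $\mathcal{J}\times \BR$.
The representations $\pi_P\otimes \sigma_{P,r}$ of $F\otimes_{\min} F\cong F$ are pairwise disjoint, and they generate $P\,\bar\otimes\, \CL(\ell_2)\cong P$.
We obtain projections $e_{P,r}\in A^{**}$, with pairwise orthogonal central supports $c_{P,r}$, such that $e_{P,r}A^{**}e_{P,r}\cong P$.
As $e_{P,r}$ is the support of a normal state, the algebra $c_{P,r}A^{**}$ is generated by a cyclic representation of $A$, and so it is $\sigma$-finite.
Hence, the properly infinite projection $e_{P,r}$ is equivalent to $c_{P,r}$, and $c_{P,r}A^{**}\cong P$.
Thus, $\mathcal{R}$ is isomorphic to a central summand of $A^{**}_\infty$.
The Cantor--Bernstein argument for central summands completes the proof.
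\end{proof}

\section{Dual spaces of reduced group $C^*$-algebras and crossed products}

We begin with a general fact.
If a representation can be approximated by normal completely bounded maps defined on a von Neumann algebra $M$, then its standard bimodule is weakly contained in that of $M$.
No positivity is required of the maps.

\begin{prop}\label{prop:weak-cont}
Let $\rho:A\to M$ and $\pi:A\to N$ be $^*$-homomorphisms with weak-$^*$-dense ranges into $\sigma$-finite von Neumann algebras.
Suppose that $T_k:M\to N$ $(k\in \BN)$ are normal linear maps with $\Lambda := \sup_k\|T_k\|_\cb<\infty$ and
$$\|T_k(\rho(a)) - \pi(a)\|\to 0\qquad (a\in A).$$
Then $\|\pi^\st(t)\|\leq \|\rho^\st(t)\|$ for every $t\in A\odot \bar A$.
\end{prop}
\begin{proof}
Fix faithful normal states $\omega$ on $N$ and $f_0$ on $M$.
For a given $k$, Wittstock's factorization theorem gives a representation $\theta$ of $M$ on a Hilbert space $\KK$ and operators $V,W:L^2(N)\to \KK$, of norm at most $\Lambda^{1/2}$, with $T_k = V^*\theta(\cdot)W$.
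As $T_k$ is normal, the singular part of $\theta$ contributes nothing, and we may assume that $\theta$ is normal.
Define
$$f(y) := f_0(y) + \Lambda\la \theta(y)W\xi_\omega,W\xi_\omega\ra + \Lambda\la \theta(y)V\xi_\omega,V\xi_\omega\ra\qquad (y\in M).$$
This is a faithful normal positive functional with $f(1)\leq 1+2\Lambda^2$.
Moreover,
$$\|T_k(y)\xi_\omega\|^2\leq \Lambda\|\theta(y)W\xi_\omega\|^2\leq f(y^*y),\qquad \|T_k(y)^*\xi_\omega\|^2\leq \Lambda\|\theta(y^*)V\xi_\omega\|^2\leq f(yy^*).$$
If $t = \sum_j a_j\otimes \bar a_j\in \CP_A$, then Lemma \ref{lem:self-polar}(a) gives
\begin{align*}
{\sum}_j s_\omega\big(T_k(\rho(a_j)),T_k(\rho(a_j))\big) &\leq {\sum}_j s_f\big(\rho(a_j),\rho(a_j)\big)\\
&= \la \rho^\st(t)\xi_f,\xi_f\ra\ \leq\ (1+2\Lambda^2)\|\rho^\st(t)\|.
\end{align*}
The last bound does not depend on $k$.
Letting $k\to \infty$, we see that Lemma \ref{lem:haagerup} applies with $c = 1+2\Lambda^2$.
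\end{proof}

From now on, $G$ is a countably infinite group, and $\lambda$ is its left regular representation.

\begin{defn}\label{defn:groups}
(a) (\cite{CH}) The group $G$ is \emph{weakly amenable} if there are finitely supported functions $m_k:G\to \BC$, converging pointwise to $1$, such that the multipliers $\lambda_g\mapsto m_k(g)\lambda_g$ on $C^*_r(G)$ have uniformly bounded completely bounded norms.
The least possible bound is denoted by $\Lambda(G)$.

\smnoind
(b) (\cite[Chapter 15]{BO}) The group $G$ is \emph{biexact} if it is exact and the action of $G\times G$, by left and right translations, on the spectrum of $\ell_\infty(G)/c_0(G)$ is amenable.
\end{defn}

Hyperbolic groups have both properties (\cite{Oz-wa} and \cite[Chapter 15]{BO}), and both properties pass to subgroups.
For free groups, one has $\Lambda(G) = 1$ (\cite{DCH}).

\medskip

Let $\alpha$ be an action of $G$ on a separable $C^*$-algebra $B$, and put $A := B\rtimes_r G$, with canonical unitaries $u_g$.
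A representation of $A$ is called \emph{regular} if it is unitarily equivalent to one of the form
$$b(\eta\otimes \delta_g) = \sigma(\alpha_{g^{-1}}(b))\eta\otimes \delta_g,\qquad u_h(\eta\otimes \delta_g) = \eta\otimes \delta_{hg},$$
where $\sigma$ is a representation of $B$.
Let $z\in A^{**}$ be the smallest central projection that supports all the regular representations.
Then $zA^{**}$ is the von Neumann algebra crossed product $B^{**}\,\bar\rtimes\, G$.
A representation of $A$ is called \emph{singular} if it is supported by $1-z$; that is, if it is disjoint from every regular representation.
When $B = \BC$, the representations of $A$ are the tempered representations of $G$, and $zA^{**} = L(G)$.

\medskip

Consider a representation $\pi$ of $A$ on a separable Hilbert space.
We set
$$N := \pi(A)'',\qquad P := \pi(B)''\qquad\text{and}\qquad M := P\,\bar\rtimes\, G,$$
where $G$ acts on $P$ by $\mathrm{Ad}\,\pi(u_g)$.
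Both $N$ and $M$ have separable preduals.
Let $v_g\in M$ be the canonical unitaries, and let $E:M\to P$ be the canonical normal conditional expectation.
The formula $\rho(bu_g) := \pi(b)v_g$ defines a $^*$-homomorphism $\rho:A\to M$ with weak-$^*$-dense range.

\begin{prop}\label{prop:bimod}
Let $A$, $\pi$ and $\rho$ be as above, and assume that $G$ is weakly amenable.

\smnoind
(a) One has $\|\pi^\st(t)\|\leq \|\rho^\st(t)\|$ for every $t\in A\odot \bar A$.

\smnoind
(b) If, in addition, $G$ is biexact, $B$ is nuclear and $\pi$ is singular, then $\pi^\st$ is min-continuous.
\end{prop}
\begin{proof}
(a) Let $(m_k)$ be as in Definition \ref{defn:groups}(a), with bound $\Lambda$.
The formula $bu_g\mapsto bu_g\otimes \lambda_g$ defines an embedding of $A$ into $A\otimes_{\min}C^*_r(G)$.
Hence, $S_k(bu_g) := m_k(g)bu_g$ defines maps $S_k:A\to A$ with $\|S_k\|_\cb\leq \Lambda$, and they converge pointwise to $\id_A$.
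Put
$$T_k(y) := {\sum}_{g\in G}m_k(g)E(yv_g^*)\pi(u_g)\in N\qquad (y\in M).$$
The sum is finite, and so $T_k:M\to N$ is normal.
Moreover, $T_k\circ \rho = \pi\circ S_k$.
The image of the open unit ball of $M_n(A)$ is weak-$^*$-dense in the unit ball of $M_n(M)$, by Kaplansky's density theorem.
Therefore, $\|T_k\|_\cb\leq \Lambda$, and Proposition \ref{prop:weak-cont} applies.

\smnoind
(b) Let us first recall the standard form of $M$.
Choose a faithful normal state $\varphi$ on $P$, and let $\KH_g$ be the closure of $v_gP\xi_{\varphi\circ E}$.
Then $L^2(M) = \bigoplus_{g\in G}\KH_g$.
The algebra $P$ leaves each $\KH_g$ invariant, $v_h\KH_g = \KH_{hg}$ and $J\KH_g = \KH_{g^{-1}}$.
We let $\ell_\infty(G)$ act on $L^2(M)$ diagonally with respect to this decomposition.
This action commutes with $\rho^\st(B\odot \bar B)$, and
\begin{equation}\label{eqt:translate}
\rho^\st(u_h\otimes \bar u_l)\KH_g = \KH_{hgl^{-1}}\qquad (g,h,l\in G).
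\end{equation}

Fix a faithful normal state $\omega$ on $N$, and put $\Phi(t) := \la \pi^\st(t)\xi_\omega,\xi_\omega\ra$.
By part (a), $\Phi$ is a state on the separable $C^*$-algebra generated by the range of $\rho^\st$.
It is therefore the limit of a sequence of convex combinations of vector states.
In other words, there are unit vectors $\zeta_i\in L^2(M)\otimes \ell_2$ with
$$\Phi(t) = {\lim}_i\big\la (\rho^\st(t)\otimes 1)\zeta_i,\zeta_i\big\ra\qquad (t\in A\odot \bar A).$$
Let $\KK$ be the ultrapower of $L^2(M)\otimes \ell_2$ along a free ultrafilter on $\BN$, and let $\zeta\in \KK$ be the class of $(\zeta_i)$.
Denote by $\nu$ the representation of $\CL(L^2(M))$ on $\KK$ by constant sequences, and set $\Sigma := \nu\circ \rho^\st$.
Then $\Phi(t) = \la \Sigma(t)\zeta,\zeta\ra$.

Let $p_g\in \ell_\infty(G)$ be the indicator function of $\{g\}$, and put
$$e := {\sum}_{g\in G}\nu(p_g)\in \CL(\KK),$$
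where the sum converges strongly.
This projection commutes with $\nu(\ell_\infty(G))$ and, by Relation \eqref{eqt:translate}, with the range of $\Sigma$.

We claim that $e\zeta = 0$.
In fact, $e\KK$ is the orthogonal sum of the subspaces $\nu(p_g)\KK$.
Each of them is invariant under $\Sigma(B\otimes 1)$, and $\Sigma(u_h\otimes 1)$ maps $\nu(p_g)\KK$ onto $\nu(p_{hg})\KK$.
This means that the representation $a\mapsto \Sigma(a\otimes 1)$ of $A$ on $e\KK$ is regular.
So the positive functional
$$a\mapsto \la \Sigma(a\otimes 1)e\zeta,e\zeta\ra$$
is supported by $z$.
On the other hand, it is dominated by $\Phi(\cdot\otimes 1) = \omega\circ \pi$, which is supported by $1-z$.
Hence it is zero, and the claim follows.

On $(1-e)\KK$, the representation $\nu$ annihilates $c_0(G)$.
We thus have three mutually commuting representations on $(1-e)\KK$, of $C := \ell_\infty(G)/c_0(G)$, of $B$ and of $\bar B$.
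Since $C$ and $B$ are nuclear, they define a representation of $C\otimes_{\min}B\otimes_{\min}\bar B$.
Let $G\times G$ act on $C$ by left and right translations, on $B$ through its first coordinate, and on $\bar B$ through its second coordinate.
By Relation \eqref{eqt:translate}, the unitaries $\Sigma(u_h\otimes \bar u_l)$ make this representation covariant.
Biexactness and Theorem \ref{thm:known}(c) imply that it extends to the reduced crossed product
$$(C\otimes_{\min}B\otimes_{\min}\bar B)\rtimes_r(G\times G),$$
which contains $(B\otimes_{\min}\bar B)\rtimes_r(G\times G) = A\otimes_{\min}\bar A$.
Consequently, the restriction of $\Sigma$ to $(1-e)\KK$ is min-continuous.
Since $\zeta\in (1-e)\KK$, the state $\Phi$ is min-continuous, and so is its GNS representation $\pi^\st$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $G$ be a weakly amenable biexact group, acting on a separable nuclear $C^*$-algebra $B$.
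Then every singular representation of $B\rtimes_r G$ generates an injective von Neumann algebra.
In other words,
$$(B\rtimes_r G)^{**} = (B^{**}\,\bar\rtimes\, G)\oplus Q,$$
where $Q$ is injective.
\end{thm}
\begin{proof}
Put $A := B\rtimes_r G$.
The algebra $Q = (1-z)A^{**}$ is a product of algebras of the form $N = \pi(A)''$, with $\pi$ cyclic and singular.
It suffices to show that each such $N$ is injective.

By Proposition \ref{prop:bimod}(b), $\pi^\st$ is min-continuous.
The algebra $A$ is exact, because $B$ and $G$ are (see \cite[Chapter 10]{BO}).
Theorem \ref{thm:known}(b) then shows that $x\otimes \bar b\mapsto xJ\pi(b)J$ defines a representation of $N\otimes_{\min}\bar A$ on $L^2(N)$.
By Arveson's theorem, it extends to a unital completely positive map
$$\Xi:\CL(L^2(N))\otimes_{\min}\bar A\to \CL(L^2(N)).$$
The subalgebra $1\otimes \bar A$ lies in the multiplicative domain of $\Xi$.
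Hence, $\Xi(x\otimes 1)$ belongs to $(J\pi(A)J)' = N$ for every $x\in \CL(L^2(N))$.
The map $x\mapsto \Xi(x\otimes 1)$ is therefore a conditional expectation from $\CL(L^2(N))$ onto $N$.
\end{proof}

For $B = \BC$, the injective summand can be identified, and this determines the dual operator system.

\begin{thm}\label{thm:dual}
Let $G$ and $H$ be non-amenable groups that are weakly amenable and biexact.

\smnoind
(a) One has $C^*_r(G)^{**}\cong L(G)\oplus \CO_2^{**}$, and the second summand is the largest injective central summand.

\smnoind
(b) The following statements are equivalent.
\begin{enumerate}
\item $L(G)\cong L(H)$.
\item There is a completely isometric complete order isomorphism from $C^*_r(G)^\rd$ onto $C^*_r(H)^\rd$.
\item There is a bounded complete order isomorphism from $C^*_r(G)^\rd$ onto $C^*_r(H)^\rd$.
\end{enumerate}

\smnoind
(c) Every properly infinite von Neumann algebra generated by a representation of $C^*_r(G)$ is injective.
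If $L(G)$ is a factor, then $\lambda$ is the only non-injective factor representation of $C^*_r(G)$, up to quasi-equivalence.
\end{thm}
\begin{proof}
(a) Put $A := C^*_r(G)$.
We first recall why $A^{**}$ has no non-zero finite injective central summand.
Otherwise, there is a representation $\pi$ of $A$ that generates an injective von Neumann algebra with a faithful normal tracial state $\tau$.
By Theorem \ref{thm:known}(a), the formula $a\otimes \bar b\mapsto \tau(\pi(a)\pi(b)^*)$ defines a state on $A\otimes_{\min}\bar A$.
This state takes the value $1$ at each $\lambda_g\otimes \bar\lambda_g$.
As $\lambda\otimes \bar\lambda$ is a multiple of $\lambda$, the trivial representation is weakly contained in $\lambda$, and $G$ is amenable.

It follows that $L(G)$ has no non-zero injective central summand, and that the algebra $Q$ in Theorem \ref{thm:main} is properly infinite.
Thus, $Q = A^{**}_\infty$, and it is the largest injective central summand of $A^{**}$.
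Since $L(G)$ is not of type I, neither is $A$.
Lemma \ref{lem:inj-part} now gives $Q\cong \CO_2^{**}$.

\smnoind
(b) $(1)\Rightarrow(2)$.
By part (a), the biduals of $C^*_r(G)$ and $C^*_r(H)$ are $^*$-isomorphic.
The conclusion follows from the remark after Relation \eqref{eqt:d-norm}.

\noindent
$(2)\Rightarrow(3)$.
This is clear.

\noindent
$(3)\Rightarrow(1)$.
The adjoint of the given map is a complete order isomorphism $\chi$ from $C^*_r(H)^{**}$ onto $C^*_r(G)^{**}$.
The element $h := \chi(1)$ is an order unit, and hence is invertible.
The map $h^{-1/2}\chi(\cdot)h^{-1/2}$ is a unital complete order isomorphism of $C^*$-algebras, and so it is a $^*$-isomorphism.
It preserves the largest injective central summands.
By part (a), it restricts to a $^*$-isomorphism from $L(H)$ onto $L(G)$.

\smnoind
(c) A von Neumann algebra generated by a representation of $C^*_r(G)$ is the direct sum of a central summand of $L(G)$ and an injective algebra.
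Both statements follow, since $L(G)$ is finite and is not injective.
\end{proof}

The isomorphism in (2) above is not claimed to be weak-$^*$-continuous.
By \cite{Ng}, a weak-$^*$-continuous one exists only when the two $C^*$-algebras are themselves isomorphic as operator systems.

\medskip

\begin{cor}\label{cor:ap}
Let $G$ be a weakly amenable biexact group.
There is a net of finite rank maps on the dual operator space $C^*_r(G)^*$, with completely bounded norms at most $\Lambda(G)$, that converges to the identity in the point-norm topology.
In particular, $C^*_r(\BF_n)^*$ has the completely contractive approximation property, and hence the metric approximation property, for $2\leq n\leq \infty$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, $C^*_r(G)^* = L(G)_*\oplus_1 Q_*$ with $Q$ injective.
Take multipliers $m_k$ as in Definition \ref{defn:groups}(a), with bound $\Lambda(G)$.
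They extend to normal finite rank maps on $L(G)$ with the same bound.
Their preadjoints converge in the point-norm topology to the identity of $L(G)_*$, because the Fourier coefficient functionals span a dense subspace.

The preadjoints of the maps $\delta_i\circ \gamma_i$ in Theorem \ref{thm:known}(a) are finite rank complete contractions on $Q_*$.
They converge to the identity in the point-weak topology, and so suitable convex combinations converge in the point-norm topology.
We take the direct sums of the two families.
The completely bounded norm of such a sum is the maximum of the two norms, as one sees from its adjoint on $L(G)\oplus Q$.
\end{proof}

The same maps work on the operator system $C^*_r(G)^\rd$, with bound $4\Lambda(G)$.
We do not know whether the completely bounded approximation property passes from an arbitrary $C^*$-algebra to its dual space.

\medskip

We now turn to tensor products.
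Let $S$ be a unital operator system.
The formula $F(a\otimes x) = \phi(x)(a)$ identifies positive functionals $F$ on $A\otimes_{\max}S$ with completely positive maps $\phi:S\to A^\rd$ (see \cite[\S 5]{KPTT}).
We write $\mathrm{CP}(S,L(G)_*)$ for the cone of those maps that take values in $L(G)_*\subseteq C^*_r(G)^\rd$.

\begin{cor}\label{cor:tensor}
If $G$ is weakly amenable and biexact, then for every unital operator system $S$,
$$\big((C^*_r(G)\otimes_{\max}S)^*\big)^+ = \big((C^*_r(G)\otimes_{\min}S)^*\big)^+ + \mathrm{CP}(S,L(G)_*).$$
\end{cor}
\begin{proof}
Put $A := C^*_r(G)$.
The right hand side is clearly contained in the left hand side.
Conversely, the central projection $z$ splits a completely positive map $\phi:S\to A^\rd$ into completely positive maps $\phi_1:S\to L(G)_*$ and $\phi_2:S\to Q_*$.
The second one defines a positive functional $F_2$ on $Q\otimes_{\max}S$ that is normal in the first variable.

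Let $\kappa:A\to Q$ be the canonical map, and let $\gamma_i$ and $\delta_i$ be as in Theorem \ref{thm:known}(a) for $Q$.
If $w\in (A\otimes_{\min}S)^+$, then $(\gamma_i\circ\kappa\otimes \id)(w)\in M_{n_i}(S)^+$.
Hence, $(\delta_i\circ\gamma_i\circ\kappa\otimes \id)(w)$ is positive in $Q\otimes_{\max}S$.
Applying $F_2$ and passing to the limit, we get $F_2((\kappa\otimes \id)(w))\geq 0$.
Thus, $\phi_2$ defines a positive functional on $A\otimes_{\min}S$.
\end{proof}

Finally, we show that both assumptions on $G$ are needed in Theorem \ref{thm:main}, even when $B = \BC$.

\begin{eg}\label{eg:sharp}
(a) The group $\BF_2\times \BF_2$ is weakly amenable.
Let $\sigma$ be an irreducible tempered representation of $\BF_2$; it is infinite dimensional.
The tempered representation $\lambda\otimes \sigma$ of $\BF_2\times \BF_2$ generates the factor $L(\BF_2)\,\bar\otimes\, \CL(\ell_2)$.
This factor is properly infinite, so the representation is singular, but it is not injective.

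\smnoind
(b) The group $\BZ^2\rtimes SL_2(\BZ)$ is biexact (\cite{Oz-ex}).
Its representation on $\ell_2(SL_2(\BZ))$ is tempered, because $\BZ^2$ is amenable.
It is singular, because $\BZ^2$ acts trivially.
However, it generates the non-injective algebra $L(SL_2(\BZ))$.
\end{eg}

\appendix
\section{Two remarks}

\subsection{Rapid decay in place of weak amenability.}
Recall that a finitely generated group $G$ has \emph{rapid decay} if there is a polynomial $p$ such that $\|a\|\leq p(r)\|a\|_2$ whenever $a\in C^*_r(G)$ is supported in the ball of radius $r$.
Free groups have this property by \cite{Haa}, and hyperbolic groups have it by \cite{dlH, Jol}.

\begin{prop}
If $G$ is biexact and has rapid decay, then every singular representation of $C^*_r(G)$ generates an injective von Neumann algebra.
\end{prop}
\begin{proof}
Weak amenability was only used to obtain Proposition \ref{prop:bimod}(a), in which $\rho = \lambda$ when $B = \BC$.
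Put $A := C^*_r(G)$, and consider $t = \sum_j a_j\otimes \bar a_j\in \CP_A$, with all the $a_j$ supported in the ball of radius $r$.
If $\tau$ is the canonical trace, then
$$\|t\|_{\max}\leq {\sum}_j\|a_j\|^2\leq p(r)^2{\sum}_j\|a_j\|_2^2 = p(r)^2\la \lambda^\st(t)\xi_\tau,\xi_\tau\ra\leq p(r)^2\|\lambda^\st(t)\|.$$
Applying this to $(t^*t)^n$, we get $\|t\|_{\max}^{2n}\leq p(2nr)^2\|\lambda^\st(t)\|^{2n}$.
Hence, $\|t\|_{\max}\leq \|\lambda^\st(t)\|$.
By density, this holds for all $t\in \CP_A$.
Lemma \ref{lem:haagerup} now gives the conclusion of Proposition \ref{prop:bimod}(a), and the rest of the proof is unchanged.
\end{proof}

\subsection{A version without groups.}
The proof of Theorem \ref{thm:main} does not use a trace, and it can be carried out under the following abstract assumptions.

\begin{prop}
Let $A$ be a separable weak-$^*$-dense $C^*$-subalgebra of a von Neumann algebra $M$ with separable predual, and let $\rho:A\to M$ be the inclusion.
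Assume that
\begin{itemize}
\item there are normal finite rank maps $T_k:M\to A$, with $\sup_k\|T_k\|_\cb<\infty$, that converge on $A$ to the identity in the point-norm topology;
\item the composition of $\rho^\st$ with the quotient map onto the Calkin algebra of $L^2(M)$ is min-continuous.
\end{itemize}
Then $A^{**} = M\oplus Q$ with $Q$ injective.
\end{prop}
\begin{proof}
The first assumption gives the completely bounded approximation property of $A$, so $A$ is exact (see \cite[Chapter 12]{BO}).
Let $\pi$ be a cyclic representation of $A$ that is disjoint from $\rho$.
Proposition \ref{prop:weak-cont}, applied to the maps $\pi\circ T_k$, gives $\|\pi^\st(t)\|\leq \|\rho^\st(t)\|$.

Define $\KK$, $\nu$, $\Sigma$ and $\zeta$ as in the proof of Proposition \ref{prop:bimod}(b).
This time, let $e$ be the support projection of the image under $\nu$ of the compact operators.
On $e\KK$, the representation $\nu$ is a multiple of the identity representation, and so $\Sigma(\cdot\otimes 1)$ is a multiple of $\rho$ there.
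Disjointness gives $e\zeta = 0$, as before.
On $(1-e)\KK$, the representation $\nu$ factors through the Calkin algebra, and so $\Sigma$ is min-continuous there.
Thus, $\pi^\st$ is min-continuous.
The proof of Theorem \ref{thm:main} now shows that $\pi(A)''$ is injective.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO}
C.A. Akemann and P.A. Ostrand, On a tensor product $C^*$-algebra associated with the free group on two generators, J. Math. Soc. Japan \textbf{27} (1975), 589-599.

\bibitem{BMO}
J. Bannon, A. Marrakchi and N. Ozawa, Full factors and co-amenable inclusions, Comm. Math. Phys. \textbf{378} (2020), 1107-1121.

\bibitem{BO}
N.P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Studies in Math. \textbf{88}, Amer. Math. Soc. (2008).

\bibitem{CE}
M.-D. Choi and E.G. Effros, Injectivity and operator spaces, J. Funct. Anal. \textbf{24} (1977), 156-209.

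\bibitem{CE-inj}
M.-D. Choi and E.G. Effros, Nuclear $C^*$-algebras and injectivity: the general case, Indiana Univ. Math. J. \textbf{26} (1977), 443-446.

\bibitem{CE-app}
M.-D. Choi and E.G. Effros, Nuclear $C^*$-algebras and the approximation property, Amer. J. Math. \textbf{100} (1978), 61-79.

\bibitem{Con74}
A. Connes, Caract\'erisation des espaces vectoriels ordonn\'es sous-jacents aux alg\`ebres de von Neumann, Ann. Inst. Fourier \textbf{24} (1974), 121-155.

\bibitem{Con76}
A. Connes, Classification of injective factors, Ann. of Math. \textbf{104} (1976), 73-115.

\bibitem{CH}
M. Cowling and U. Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one, Invent. Math. \textbf{96} (1989), 507-549.

\bibitem{DN}
M. Dannem\"uller and T. Netzer, Operator systems in duality, preprint (arXiv:2608.16395).

\bibitem{DCH}
J. De Canni\`ere and U. Haagerup, Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups, Amer. J. Math. \textbf{107} (1985), 455-500.

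\bibitem{Ell}
G.A. Elliott, On approximately finite-dimensional von Neumann algebras, II, Canad. Math. Bull. \textbf{21} (1978), 415-418.

\bibitem{EW}
G.A. Elliott and E.J. Woods, The equivalence of various definitions for a properly infinite von Neumann algebra to be approximately finite dimensional, Proc. Amer. Math. Soc. \textbf{60} (1976), 175-178.

\bibitem{Haa}
U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, Invent. Math. \textbf{50} (1979), 279-293.

\bibitem{dlH}
P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{307} (1988), 771-774.

\bibitem{Jol}
P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, Trans. Amer. Math. Soc. \textbf{317} (1990), 167-196.

\bibitem{KPTT}
A. Kavruk, V.I. Paulsen, I.G. Todorov and M. Tomforde, Tensor products of operator systems, J. Funct. Anal. \textbf{261} (2011), 267-299.

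\bibitem{Mar}
O. Mar\'echal, Une remarque sur un th\'eor\`eme de Glimm, Bull. Sci. Math. (2) \textbf{99} (1975), 41-44.

\bibitem{Ng}
C.-K. Ng, Dual spaces of operator systems, J. Math. Anal. Appl. \textbf{508} (2022), 125890.

\bibitem{NT}
C.-K. Ng and X.-R. Tan, Predual and tight operator systems, preprint (arXiv:2607.28911).

\bibitem{Oz-solid}
N. Ozawa, Solid von Neumann algebras, Acta Math. \textbf{192} (2004), 111-117.

\bibitem{Oz-wa}
N. Ozawa, Weak amenability of hyperbolic groups, Groups Geom. Dyn. \textbf{2} (2008), 271-280.

\bibitem{Oz-ex}
N. Ozawa, An example of a solid von Neumann algebra, Hokkaido Math. J. \textbf{38} (2009), 557-561.

\bibitem{OP}
N. Ozawa and S. Popa, On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra, Ann. of Math. \textbf{172} (2010), 713-749.

\bibitem{Ped}
G.K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, London Math. Soc. Mono. \textbf{14}, Academic Press (1979).

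\bibitem{Pis95}
G. Pisier, Projections from a von Neumann algebra onto a subalgebra, Bull. Soc. Math. France \textbf{123} (1995), 139-153.

\bibitem{Pis20}
G. Pisier, \emph{Tensor products of $C^*$-algebras and operator spaces: the Connes--Kirchberg problem}, London Math. Soc. Student Texts \textbf{96}, Cambridge Univ. Press (2020).

\bibitem{PV}
S. Popa and S. Vaes, Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups, J. Reine Angew. Math. \textbf{694} (2014), 215-239.

\bibitem{PW}
W. Pusz and S.L. Woronowicz, Functional calculus for sesquilinear forms and the purification map, Rep. Math. Phys. \textbf{8} (1975), 159-170.

\bibitem{Wor}
S.L. Woronowicz, Selfpolar forms and their applications to the $C^*$-algebra theory, Rep. Math. Phys. \textbf{6} (1974), 487-495.

\end{thebibliography}
\end{document}
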